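# The monotone complexity of parity games is $n^{\Theta(\log n/\log\log n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Czerwiński, Daviaud, Fijalkow, Jurdziński, Lazić and Parys proved a quasi-polynomial barrier for solving parity games with universal trees or strong separating automata. We determine the barrier for arbitrary monotone circuits: $n$-vertex parity games have monotone circuit complexity $n^{\Theta(\log n/\log\log n)}$. The lower bound answers both of their open questions for all automata usable in the separation approach. The upper bound is smaller than any universal tree. It also improves the translation of alternating parity automata into alternating weak automata from $n^{O(\log n)}$ to $n^{O(\log n/\log\log n)}$ states.

## 1. Introduction

A *parity game* is played by Even and Odd on a directed graph whose edges carry priorities in $[d]=\{1,\dots,d\}$. The owner of the current vertex chooses an outgoing edge, and loses if there is none. Even wins an infinite play if the largest priority seen infinitely often is even.

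Fix $n$ vertices for each player and a start vertex owned by Even. Take one Boolean variable for each possible edge $(u,p,v)$ with priority $p$. An edge of Even is present when its variable is 1, and an edge of Odd is present when its variable is 0. Then "Even wins" is a monotone function. Let $M(n,d)$ be the least size, counting inputs, of a circuit of binary AND and OR gates and constants that computes it. Logarithms are binary.

### Previous results

Calude et al. [3] gave the first quasi-polynomial algorithm. Their construction and the universal trees of Jurdziński and Lazić [12] give $M(n,d)\le n^{O(\log d)}$.

Call a graph *even* (*odd*) if the largest priority on every cycle is even (odd). An *$(n,d)$-separator* is an automaton that accepts the priority sequences of infinite paths in even $n$-vertex graphs and rejects those in odd ones. It is *strong* if it rejects every sequence won by Odd. Czerwiński et al. [6] proved that universal trees and strong safety separators have size at least $n^{\log(d/\log n)-2}$. They asked whether quasi-polynomial lower bounds also hold for:

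1. safety separators that are not strong;
2. separators that are parity automata with logarithmically many priorities, as in Lehtinen's method [15].

Kozachinskiy and Vyalyi [13] obtained bounds for the first question under a restriction on acceptance time. They noted that no superlinear bound was known without it.

Alternating parity word automata can be translated into alternating weak automata. The exponential translation of Kupferman and Vardi [14] was made quasi-polynomial by Boker and Lehtinen [2]. Daviaud, Jurdziński and Lehtinen [7] improved it to $n^{O(\log d)}$ states using universal trees.

In 2026, OpenAI announced a polynomial-time algorithm for mean-payoff games, and hence for parity games; see Comin [5] for an account and explicit bounds. That result gives no monotone circuits, and we do not use it. To my knowledge, no superpolynomial lower bound on $M(n,d)$ was known.

### New results

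**Theorem 1.** There are constants $c,C>0$ such that, for all large $n$ and $\log^2 n\le d\le n$,
$$n^{\,c\log d/\log\log n}\;\le\; M(n,d)\;\le\; n^{\,C\log d/\log\log d}.$$
In particular, $M(n,n)=n^{\Theta(\log n/\log\log n)}$.

Thus polynomial-size circuits for parity games must use negation, yet universal trees are not the best monotone method.

The separation approach replaces a game $G$ by its product with an automaton. The automaton reads the play, Even resolves its nondeterminism, and its acceptance condition decides the winner. Say that the automaton *solves $n$-vertex games* if this preserves the winner of every game with at most $n$ vertices, priorities in $[n]$ and no dead ends. This covers all deterministic separators and all good-for-separation automata of [6].

**Theorem 2.** If a parity automaton with $s$ states and $e$ priorities solves $n$-vertex games, then $s\cdot2^e\ge n^{\Omega(\log n/\log\log n)}$. This holds even if the automaton also reads vertex names.

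The cases $e=2$ and $e=O(\log n)$ answer the two questions of [6]. Section 6 shows that some restriction on nondeterminism is necessary.

**Theorem 3.** Every alternating parity automaton on infinite words with $n$ states and priorities in $[d]$, where $16\le d\le n+1$, is equivalent to an alternating weak automaton with $n^{O(\log d/\log\log d)}$ states.

The upper bounds concern size only; we do not analyse construction time.

The proofs add a progress measure of Even to one of Odd. The sum orders the vertices, but neither player alone knows this order. Section 3 shows that the order is hard to certify, and Section 4 shows that a small monotone circuit would certify it. Section 5 gives the matching construction.

## 2. Preliminaries

We use positional determinacy: the winner of a parity game, on a finite or infinite graph, has a positional winning strategy [8].

Order $\mathbb Z^d$ lexicographically, with coordinate $d$ most significant, and let $e_p$ be the $p$th unit vector. For $u\ne0$, let $\operatorname{lead}(u)=\pm p$, where $p$ is the highest nonzero coordinate and the sign is that of $u_p$. Put $\operatorname{lead}(0)=0$. The function $\operatorname{lead}$ is nondecreasing.

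An *E-vector* vanishes in all even coordinates, and an *O-vector* in all odd coordinates. Write $u|_p$ for the restriction of $u$ to coordinates $\ge p$. A step $(u,p,u')$ between E-vectors is *legal* if $u|_p\ge u'|_p$, strictly when $p$ is odd. For O-vectors we require strictness when $p$ is even.

In the following facts, $u,u'$ are E-vectors and $v,v'$ are O-vectors.

**(V1)** The condition $\operatorname{lead}(u+v)=\ell$ is the conjunction of a condition on $u$ and a condition on $v$, called its *halves*. If $\ell=0$, both leads are 0. Otherwise the vector supported on the parity of $\ell$ has lead $\ell$, and the other has lead strictly between $-|\ell|$ and $|\ell|$. Each half confines a lead to an interval.

**(V2)** If $(u,p,u')$ and $(v,p,v')$ are both legal, then $u'+v'<u+v$. Conversely, if $u'+v'<u+v$, then both steps are legal for $p=\operatorname{lead}(u+v-u'-v')$.

**(V3)** A finite graph is even if and only if its vertices can be labelled by E-vectors so that every edge is legal. The same holds for odd graphs and O-vectors.

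The first two facts follow from the definitions. The labellings in (V3) are progress measures [11]. To obtain one, let the label of $x$ have, in each odd coordinate $p$, the largest number of $p$-edges on a path from $x$ with no higher priority. Conversely, a legal cycle with odd largest priority $p$ would strictly decrease $u|_p$.

## 3. A lower bound for rankings

A *system* consists of a finite set $V$, a finite set $\mathcal A$ of maps from $V$ to E-vectors, and a finite set $\mathcal B$ of maps from $V$ to O-vectors. Given $(a,b)\in\mathcal A\times\mathcal B$, put $\varphi=a+b$, and write $y\prec x$ if $\varphi(y)<\varphi(x)$. A *rectangle* is a product of a subset of $\mathcal A$ and a subset of $\mathcal B$.

A *ranking* on a rectangle $A\times B$ is a set of triples $(x,R,r)$, with $x\in V$, $R$ a rectangle and $r$ an integer. We require that for every $(a,b)\in A\times B$ all the numbers
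$$T_x(a,b)=\min\{r:\ (x,R,r)\text{ is a triple and }(a,b)\in R\}$$
are finite, and that $y\prec x$ implies $T_y(a,b)<T_x(a,b)$. Its *size* is the number of triples.

Fix integers $k\ge2$ and $D\ge3$. The *comb of order 0* has one element and only the zero maps. The *comb of order $t$* has
$$V_t=\{*\}\cup([k]\times V_{t-1}),\qquad \mathcal A_t=([D]\times\mathcal A_{t-1})^k,\qquad \mathcal B_t=([D]\times\mathcal B_{t-1})^k.$$
The tuples $a=(\alpha_j,a_j)_{j\in[k]}$ and $b=(\beta_j,b_j)_{j\in[k]}$ denote the maps with $a(*)=b(*)=0$ and
$$a(j,v)=a_j(v)+e_{2D(t-1)+2\alpha_j+1},\qquad b(j,v)=b_j(v)-e_{2D(t-1)+2\beta_j+2}.$$
Only coordinates $3,\dots,2Dt+2$ are used, and $|V_t|\le2k^t$.

The *tooth* $\{j\}\times V_{t-1}$ is ordered internally by $(a_j,b_j)$. It lies entirely below $*$ if $\alpha_j\le\beta_j$, and entirely above $*$ if $\alpha_j>\beta_j$.

**Lemma 4.** Let $s\ge1$ and $k\ge5\log(8s)$. If $A\subseteq\mathcal A_t$ and $B\subseteq\mathcal B_t$ have density at least $1/4$, then every ranking on $A\times B$ has size at least $\min\{s,(D/3)^t\}$.

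*Proof.* We use induction on $t$; the case $t=0$ is clear. Consider a ranking of size less than $s$.

*Making $T_*$ constant.* We use the deletion argument of Impagliazzo and Williams [10]. Start with $A^\circ=A$ and $B^\circ=B$. Process the triples $(*,X\times Y,r)$ in nondecreasing order of $r$:

- if $X\cap A^\circ$ has density less than $1/(8s)$ in $\mathcal A_t$, delete it from $A^\circ$;
- otherwise, if $Y\cap B^\circ$ has density less than $1/(8s)$ in $\mathcal B_t$, delete it from $B^\circ$;
- otherwise stop.

Each side loses density less than $1/8$. So we must stop, or else $T_*$ would be infinite on the nonempty set $A^\circ\times B^\circ$. When we stop, the sets $A'=X\cap A^\circ$ and $B'=Y\cap B^\circ$ have density at least $1/(8s)$, and $T_*$ has a constant value $\tau$ on $A'\times B'$.

*Choosing a tooth.* Let $A_j$ and $B_j$ be the projections of $A'$ and $B'$ to the $j$th factor. A set is contained in the product of its projections. Hence some $j$ satisfies
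$$\operatorname{dens}(A_j)\operatorname{dens}(B_j)\ge(8s)^{-2/k}\ge3/4.$$
For each $(\gamma,a)\in A_j$ fix a preimage $\hat a(\gamma,a)\in A'$, and similarly fix $\hat b(\gamma,b)\in B'$.

Call $\gamma\in[D]$ *good* if both fibres $A^\gamma=\{a:(\gamma,a)\in A_j\}$ and $B^\gamma=\{b:(\gamma,b)\in B_j\}$ have density at least $1/4$. Each condition fails for at most $D/3$ values, so at least $D/3$ values are good.

*Finding disjoint rankings.* Let $\gamma$ be good. Consider the pairs $(\hat a(\gamma,a),\hat b(\gamma,b))$ with $(a,b)\in A^\gamma\times B^\gamma$. On these pairs tooth $j$ lies below $*$, so $T_{(j,v)}<\tau$ for all $v$.

Let $\mathcal T_\gamma$ consist of the triples $((j,v),R,r)$ such that $r<\tau$ and $R$ contains one of these pairs. Pulling them back along $\hat a(\gamma,\cdot)$ and $\hat b(\gamma,\cdot)$ gives a ranking on $A^\gamma\times B^\gamma$. By induction, $|\mathcal T_\gamma|\ge(D/3)^{t-1}$.

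Suppose that $((j,v),R,r)$ belongs to both $\mathcal T_\gamma$ and $\mathcal T_{\gamma'}$, with $\gamma<\gamma'$. Since $R$ is a rectangle, it contains a pair in $A'\times B'$ with $\alpha_j=\gamma'$ and $\beta_j=\gamma$. For that pair $*\prec(j,v)$, yet $T_{(j,v)}\le r<\tau=T_*$. This is impossible. The sets $\mathcal T_\gamma$ are therefore disjoint, and the lemma follows. ∎

## 4. From circuits to rankings

We use an index gadget, as in the lifting theorems of [18, 9, 16].

### 4.1 Random projections have shallow decision trees

We need the following result [1, 17], in the form proved in [4].

**Robust sunflower lemma.** There is a constant $C_0$ with the following property. Let $0<p,\varepsilon\le1/2$ and $j\ge1$. Every family of at least $(C_0\log(j/\varepsilon)/p)^j$ sets of size $j$ has a subfamily $\mathcal F$ of at least two sets, with intersection $F_0$, such that
$$\Pr[\exists F\in\mathcal F:\ F\subseteq W\cup F_0]>1-\varepsilon.$$
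Here $W$ contains each element independently with probability $p$.

Let $Z$ and $\Sigma$ be finite sets with $|\Sigma|\ge2$. Call the elements of $Z\times[m]$ *cells*, and let $\Omega=\Sigma^{Z\times[m]}$ be the set of *tables*. For a table $\omega$ and $\iota\in[m]^Z$, define $\omega_\iota\in\Sigma^Z$ by $\omega_\iota(z)=\omega(z,\iota_z)$. A decision tree on $\Sigma^Z$ queries one coordinate at each node.

The next proof adapts Razborov's closure argument [19, 4].

**Lemma 5.** Let $Y_1,\dots,Y_L\subseteq\Omega$, and put
$$\varepsilon=\frac1{2L(m|\Sigma|+1)^{|Z|}},\qquad \kappa=C_0|\Sigma|^2\log\frac{|Z|}\varepsilon,\qquad \theta=\frac{2|\Sigma|\kappa}m.$$
There is a nonempty $\Omega'\subseteq\Omega$ such that, for every $g\in[L]$ and $w\ge0$, the set
$$P_g=\{\omega_\iota:\ \omega\in Y_g\cap\Omega'\}$$
has a decision tree of depth at most $w$, except with probability at most $\sum_{j>w}\theta^j$ over uniform $\iota$.

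*Proof.* A *pattern* is a set of triples $(z,i,c)\in Z\times[m]\times\Sigma$ with distinct first components. A table $\omega$ *matches* it if $\omega(z,i)=c$ for each triple. The vector $\iota$ *selects* it if $\iota_z=i$ for each triple.

Start with $\Omega'=\Omega$. Whenever the tables in some $Y_g\cap\Omega'$ that match some pattern form a nonempty set of density at most $\varepsilon$ in $\Omega$, delete that set. Each pair of an index $g$ and a pattern is used at most once, so at least half of $\Omega$ remains.

Fix $g$. Call a pattern *possible* if some table in $Y_g\cap\Omega'$ matches it. Those tables then have density greater than $\varepsilon$. An *obstruction* for a possible pattern $\pi$ is an inclusion-minimal pattern $\eta$, on elements of $Z$ not used by $\pi$, such that $\pi\cup\eta$ is impossible.

We claim that $\pi$ has at most $\kappa^j$ obstructions of size $j$. Suppose it has more. By averaging, there is $\sigma\in\Sigma^Z$ such that more than $(\kappa/|\Sigma|)^j$ of them use only triples $(z,i,\sigma_z)$. Regard these as sets of cells, and apply the sunflower lemma with $p=1/|\Sigma|$.

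The resulting intersection $\eta_0$ is a proper subpattern of an obstruction, so $\pi\cup\eta_0$ is possible. But a uniform table conditioned to match $\pi\cup\eta_0$ matches an obstruction with probability greater than $1-\varepsilon$. So the tables in $Y_g\cap\Omega'$ matching $\pi\cup\eta_0$ have density less than $\varepsilon$. This contradiction proves the claim.

Given $\iota$, build a decision tree as follows. Let $\pi$ be the pattern, selected by $\iota$, that records the answers so far.

- If $\pi$ is impossible, reject.
- If $\pi$ is possible and $\iota$ selects no obstruction for it, accept.
- Otherwise choose a selected obstruction and query all its elements of $Z$.

This tree decides $P_g$, because any impossible completion of a possible pattern contains an obstruction for it.

A branch with $j$ queries gives a chain $\emptyset=\pi_0\subset\dots\subset\pi_r$ with $|\pi_r|=j$. In this chain, each $\pi_{i+1}\setminus\pi_i$ occupies the cells of an obstruction for $\pi_i$. The set of all such chains is defined independently of $\iota$ and has at most $2^j(\kappa|\Sigma|)^j$ members. Each is selected with probability $m^{-j}$. Sum over $j>w$. ∎

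### 4.2 Lifting

Call a system *padded* if all its vectors vanish in coordinate 1 and it has an element $\top$ with $\varphi(\top)\ge\varphi(x)$ for all $x,a,b$.

**Proposition 6.** Let $N$ be sufficiently large and let $1\le w\le N$. Take a padded system in dimension $d\le N$ with $|V|\le N$. If $M(N^{20},d)\le N^w$, then there is a ranking of size at most $N^{9w}$ on $\mathcal A\times B$, for some $B\subseteq\mathcal B$ of density at least $1/2$.

*Proof.* Let $Z=V\times[3w+1]$, and call $(v,c)$ a *copy* of $v$. Extend the maps by $a(v,c)=a(v)+ce_1$ and $b(v,c)=b(v)$. This preserves strict inequalities between elements of $V$ and orders the copies of each element. Put
$$z_0=(\top,1),\qquad \Sigma=\{\bot\}\cup([d]\times Z),\qquad m=N^{14}.$$
Then $|Z|\le4N^2$ and $|\Sigma|\le5N^3$.

A symbol $(p,z')$ is *$a$-legal at $z$* if $(a(z),p,a(z'))$ is legal. Define *$b$-legal* in the same way. The symbol $\bot$ is never legal.

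**The games.** Odd's vertices are the cells $(z,i)$. Even's vertices are the start and the tuples $(z,i,p,z')$. Each player has at most $N^{20}$ vertices. Only the following edges will ever be present:

- start $\to(z_0,i)$, with priority 1;
- $(z,i)\to(z,i,p,z')$, with priority $p$;
- $(z,i,p,z')\to(z',i')$, with priority $p$.

In the game $G(a,\iota)$, Even has only the edges start $\to(z_0,\iota_{z_0})$ and $(z,\iota_z,p,z')\to(z',\iota_{z'})$. Odd has all his edges, except that at cells $(z,\iota_z)$ he has only the $a$-legal ones. Even is never stuck and all steps of a play are $a$-legal. By (V3), Even wins.

In the game $H(b,\omega)$, call a cell $(z,i)$ *live* if $\omega(z,i)$ is $b$-legal at $z$. Odd has only the edges $(z,i)\to(z,i,\omega(z,i))$ from live cells. Even has all her edges, except those that enter a non-live cell from the start or from the endpoint of one of Odd's edges. A play visits only live cells and makes only $b$-legal steps, so Odd wins.

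Suppose that a variable is 1 in $G(a,\iota)$ and 0 in $H(b,\omega)$. According to the type of its edge, $\sigma=\omega_\iota$ has one of three *violations*:

1. $\sigma(z_0)$ is not $b$-legal;
2. $\sigma(z)$ is $b$-legal but not $a$-legal;
3. $\sigma(z)=(p,z')$ is $b$-legal, but $\sigma(z')$ is not.

The variable determines the one or two coordinates involved.

**Choosing $\iota$.** Number the gates of a smallest circuit in topological order. For each $b$, apply Lemma 5 to the sets $Y_g=\{\omega:g(H(b,\omega))=0\}$, and call the resulting projections $P_g^b$. Here $\log(|Z|/\varepsilon)=O(N^2\log N)$, so $\theta\le N^{-2}$.

With probability at least $1-2N^wN^{-2w-2}-2N^{-2}\ge1/2$, every $P_g^b$ has a tree of depth at most $w$, and the output gate's set has a tree of depth 0. The latter set is nonempty, so it is then all of $\Sigma^Z$. Fix an $\iota$ for which this holds for all $b$ in a set $B$ of density at least $1/2$.

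For an AND gate $g$ with inputs $g',g''$ we have $P_g^b=P_{g'}^b\cup P_{g''}^b$. For an OR gate we have $P_g^b\subseteq P_{g'}^b\cap P_{g''}^b$.

**Safe assignments.** Fix $(a,b)\in\mathcal A\times B$. Let $\rho$ be a partial map from $Z$ to $\Sigma$, and let $[\rho]$ be the set of its total extensions. Call $z'$ *active* if $z'=z_0$ or some $b$-legal entry of $\rho$ has the form $(p,z')$. For $x\in V$, call $\rho$ *$x$-safe* if:

- (S1) every $b$-legal entry is $a$-legal;
- (S2) every assigned active coordinate has a $b$-legal entry;
- (S3) every active coordinate is a copy of some $v$ with $\varphi(v)\ge\varphi(x)$.

Safe assignments contain no violation. The empty assignment is $x$-safe, and restrictions of $x$-safe assignments are $x$-safe.

*Claim.* Suppose $\rho$ is $x$-safe, $|\rho|\le w$ and $y\prec x$. Then $2w$ further adaptive queries can be answered so that the resulting extension of $\rho$ is $y$-safe.

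To prove this, consider a query to an unassigned coordinate $z$. If $z$ is inactive, answer $\bot$. Otherwise let $z'$ be the highest unassigned copy of $y$ other than $z$. It exists because there are $3w+1$ copies.

We have $\varphi(z')<\varphi(z)$. If $z$ was active originally, this follows from (S3). If not, $z$ was chosen earlier as the highest available copy of $y$, so all other unassigned copies are lower.

By (V2), some symbol $(p,z')$ is both $a$-legal and $b$-legal at $z$. Answer with it. Only unassigned copies of $y$ become active, so $y$-safety is preserved. This proves the claim.

**The ranks.** Let $T_x(a,b)$ be the least gate $g$ such that
$$g(G(a,\iota))=1\quad\text{and}\quad[\rho]\subseteq P_g^b\ \text{ for some $x$-safe $\rho$ with }|\rho|\le w.\tag{1}$$
The output gate qualifies, with $\rho=\emptyset$.

Let $y\prec x$, and let $g=T_x(a,b)$ have witness $\rho$. We show that $T_y(a,b)<g$.

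- The gate $g$ is not a constant, since the constant 1 has $P_g^b=\emptyset$.
- It is not a variable. Otherwise every member of $[\rho]$ would have a violation on the same one or two coordinates. The claim assigns these coordinates without a violation.
- It is not an OR gate, since one of its inputs would then satisfy (1).

So $g=g'\wedge g''$, and both inputs are 1 on $G(a,\iota)$. Run the decision trees for $P_{g'}^b$ and $P_{g''}^b$, answering as in the claim. At least one accepts, because $[\rho]\subseteq P_{g'}^b\cup P_{g''}^b$. Its accepting branch is a $y$-safe assignment of size at most $w$, which witnesses (1) for that input. Hence $T_y(a,b)<g$.

**The rectangles.** Fix $x$, $g$ and $\rho$. For each entry of $\rho$, specify one of the following:

- the entry is not $b$-legal; or
- it is both $a$-legal and $b$-legal, and $\operatorname{lead}(\varphi(v)-\varphi(x))=\ell$. Here its target is a copy of $v$, and $\ell\in\{0,\dots,d\}$ is part of the specification.

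A specification determines whether (S2) holds. Keep those for which it does. By (V1), the pairs $(a,b)$ that meet a given specification, have $g(G(a,\iota))=1$ and have $[\rho]\subseteq P_g^b$ form a rectangle $R$. The union of these rectangles is exactly the set where $\rho$ witnesses (1).

The triples $(x,R,g)$ therefore form a ranking. Their number is at most
$$N\cdot N^w\cdot(|Z||\Sigma|+1)^w(d+2)^w\le N^{9w}.\qquad∎$$

### 4.3 The lower bound in Theorem 1

Put $N=\lfloor n^{1/20}\rfloor$, $d'=\min(d,N)$, and
$$k=\lceil\log^3n\rceil,\qquad t=\Big\lfloor\frac{\log(N/3)}{\log k}\Big\rfloor,\qquad D=\Big\lfloor\frac{d'-3}{2t}\Big\rfloor,\qquad s=(D/3)^t.$$
Then $t=\Theta(\log n/\log\log n)$. Since $d'\ge\log^2n$, we have $D\ge3\sqrt{d'}$ for large $n$. Hence $s=n^{\Omega(\log d/\log\log n)}$. Also $\log s\le\log^2n$, so $k\ge5\log(8s)$.

Add to the comb of order $t$ an element $\top$ with $a(\top)=e_{2Dt+3}$ and $b(\top)=0$. This is a padded system in dimension $d'$ with at most $N$ elements.

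Let $w=\lceil\log M(n,d)/\log N\rceil$. If $w>N$, the lower bound is immediate. Otherwise Proposition 6 applies, since $M$ is nondecreasing in both arguments. Together with Lemma 4 it gives
$$s\le N^{9w}\le(N\cdot M(n,d))^9\le M(n,d)^{18}.$$
The last step uses $M(n,d)\ge n$, which holds because inputs are counted. ∎

## 5. The upper bound

An *$(m,d)$-referee* is a finite rooted acyclic graph. Each inner node belongs to Even, belongs to Odd, or is a *reading node* with one outgoing edge for each priority in $[d]$. Each leaf is won by one player.

We require the following. Suppose the priorities supplied at reading nodes follow a path in an even graph with at most $m$ vertices. If Even knows the graph and the current vertex of the path, then she can avoid Odd's leaves. The symmetric statement must hold for Odd and odd graphs.

**Proposition 7.** For $16\le d\le m$ there is an $(m,d)$-referee with $m^{O(\log d/\log\log d)}$ nodes.

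Put $h=\lceil\log(d+1)\rceil$ and $K=\max(2,\lfloor h^{1/3}\rfloor)$. The referee will describe the sum of the two progress measures by blocks of $O(h)$ bits. Each block except the last shrinks one player's set of candidate vectors by a factor of $K$.

### 5.1 Blocks

Let $S$ be a nonempty finite set of vectors. Its *pivots* are its minimum and its elements of rank $\lceil i|S|/K\rceil$ for $i\in[K]$. They include its maximum. An interval of $S$ containing no pivot has at most $|S|/K$ elements.

Let $S$ consist of E-vectors and $T$ of O-vectors, with pivots $a_1<a_2<\cdots$ and $b_1<b_2<\cdots$. Call the sums $a_i+b_j$ *marks*; they are distinct. For $u\in S$ and $v\in T$, the *block of $(S,u,T,v)$* has two parts.

**The sketch.** The numbers $\lambda_i=\operatorname{lead}(a_{i+1}-a_i)$ are odd, and the numbers $\mu_j=\operatorname{lead}(b_{j+1}-b_j)$ are even. The sketch records how many pivots each set has. For every $i,j$ it also records the highest binary position $\delta_{ij}$ at which $\lambda_i$ and $\mu_j$ differ, and their digits there.

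The sketch determines every comparison between a $\lambda_i$ and a $\mu_j$. For $i<i'$ we have $\operatorname{lead}(a_{i'}-a_i)=\max(\lambda_i,\dots,\lambda_{i'-1})$, and similarly for the $b_j$. So the sketch determines the order of the marks.

**The location.** Let $P$ be the greatest mark with $P\le u+v$, and $P'$ the least mark with $P'\ge u+v$. The location records their index pairs, together with
$$\ell=\operatorname{lead}(u+v-P),\qquad \ell'=\operatorname{lead}(P'-u-v).\tag{2}$$

The block is *final* if $P=P'$. Its *key* is the tuple
$$\Big(-\sum_{i,j}\delta_{ij},\ \ \text{rank of $P$ among the marks},\ \ \ell,\ \ -\ell'\Big).$$
The key depends only on the block. Keys are compared lexicographically. The number of possible blocks is at most $2^{O(K^2\log h)}(d+1)^2=2^{O(h)}$.

For any block $\beta$ and any finite set $S$ of E-vectors, define $S[\beta]$ as follows. It is empty unless $S$ has the recorded number of pivots and its numbers $\lambda_i$ have the recorded digits. In that case it consists of the $u\in S$ satisfying Even's halves of (2), evaluated with the pivots of $S$. By (V1), it is an interval of $S$. Define $T[\beta]$ symmetrically.

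**Lemma 8.** Let $\beta$ be the block of $(S,u,T,v)$.

(a) We have $u\in S[\beta]$ and $v\in T[\beta]$. If $\beta$ is not final, then $S[\beta]$ or $T[\beta]$ contains no pivot of its parent set.

(b) Let $\gamma$ be any block with $u\in S[\gamma]$ and $v\in T[\gamma]$. Let $u'\in S$ and $v'\in T$ satisfy $u'+v'<u+v$, and let $\beta'$ be the block of $(S,u',T,v')$. Then either $\beta'$ has a smaller key than $\gamma$, or $\beta'=\gamma$ and $\gamma$ is not final.

*Proof.* (a) The first statement holds by definition. If both sets contained a pivot, the sum of these pivots would satisfy (2) with $\ell,\ell'>0$. It would be a mark strictly between two consecutive marks.

(b) First compare $\beta$ with $\gamma$. The actual numbers $\lambda_i$ and $\mu_j$ differ at the position recorded in $\gamma$. So each $\delta_{ij}$ in $\beta$ is at least the one in $\gamma$. If any is larger, $\beta$ has a smaller key. Otherwise the sketches agree, so the marks named by $\gamma$ really are equal or consecutive. They satisfy (2), and hence $\beta=\gamma$.

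Now compare $\beta'$ with $\beta$. Their sketches agree, and the rank of $P$ cannot increase. If $P$ is unchanged, then $u+v>P$, so $\beta$ is not final; moreover $\ell$ cannot increase. If $\ell$ is also unchanged, then $u'+v'>P$, so $P'$ is unchanged and $\ell'$ cannot decrease. Thus either the key decreases, or $\beta'=\beta$ and this block is not final. The two comparisons give (b). ∎

### 5.2 Proof of Proposition 7

Even is supposed to hold private data: a set $S$ of at most $m$ E-vectors and a current vector $u\in S$. During an update she also holds a new vector $u'\in S$. Odd is supposed to hold $T,v,v'$ in the same way.

Each node specifies *claims* by each player about that player's own data. If no data satisfy Even's claims, the node is a leaf won by Odd. Otherwise, if no data satisfy Odd's claims, it is a leaf won by Even. At every inner node, therefore, some pair of data satisfies all the claims.

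A node stores a *record* $\beta_1,\dots,\beta_q$ of blocks. Put $S_1=S$ and $S_{i+1}=S_i[\beta_i]$, and define $T_i$ likewise. The players claim $u\in S_{q+1}$ and $v\in T_{q+1}$. Each non-final block carries one further claim, either $|S_{i+1}|\le|S_i|/K$ or $|T_{i+1}|\le|T_i|/K$. Hence a record at an inner node has at most $2\log m/\log K$ non-final blocks.

To *query level $i$*, the referee asks Even for a table of the leads of all differences among the pivots of $S_i$, the vector $u$, and $u'$ if present. It then asks Odd for his table. The tables count as claims until they are forgotten.

By (V1), the two tables determine the blocks at this level. They also show which side of a non-final block contains no pivot. The referee attaches the shrinking claim to such a side, which exists by Lemma 8(a).

Starting with the empty record, the referee proceeds as follows.

1. **Complete.** While the record does not end in a final block, query level $q+1$, append the block of $(S_{q+1},u,T_{q+1},v)$, and forget the tables.
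2. **Read** a priority $p$. The players now also claim that $(u,p,u')$ and $(v,p,v')$ are legal. Set $i=1$.
3. **Update.** The players also claim $u'\in S_i$ and $v'\in T_i$. Query level $i$ and compute the block $\beta'$ of $(S_i,u',T_i,v')$.
   - If $\beta'=\beta_i$, forget the tables, increase $i$, and repeat step 3.
   - Otherwise replace $\beta_i,\dots,\beta_q$ by $\beta'$. Rename $u',v'$ as $u,v$, keep only the record and its claims, and go to step 1.

*Acyclicity.* In step 3, apply (V2) and Lemma 8(b) to any data satisfying the current claims. They show that a replacement occurs by $i=q$ at the latest, and that it lowers the key at position $i$. So the sequence of keys decreases lexicographically from one reading node to the next. Between reading nodes, first $i$ increases and then the record grows. The graph is therefore acyclic.

*Correctness.* Given an even graph, Even takes a labelling from (V3). She lets $S$ be its image and $u$ the label of the current vertex, and she answers truthfully. Her claims after a reading node are true because the supplied edge is legal.

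Whenever the referee computes a block, some data satisfy Odd's current claims. Pair those data with Even's actual data. By Lemma 8(a), the new claims are true of this pair. Hence Even's claims remain true whatever Odd does, and she never reaches his leaves. The argument for Odd is symmetric.

*Size.* A record takes $O(h\log m/\log h)$ bits. The tables take $O(K^2h)=O(h^{5/3})$ bits, and the remaining counters take $O(\log m)$ bits. Since $m\ge d$, the total is $O(h\log m/\log h)$. ∎

### 5.3 The upper bound in Theorem 1

Take a $(2n,d)$-referee. Play it together with the parity game: at each reading node, make one move in the parity game and supply its priority. A player who is stuck loses.

The winner of the parity game also wins this finite game. Indeed, the reachable subgraph of a positional winning strategy is even or odd, as appropriate.

Let $W(r,v)$ say that Even wins from referee node $r$ and game vertex $v$. At a leaf it is a constant. At a node of Even or Odd it is an OR or AND over successors. At a reading node with successors $r_p$, it is
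$$\bigvee_{p,v'}\big(X_{v,p,v'}\wedge W(r_p,v')\big)\qquad\text{or}\qquad\bigwedge_{p,v'}\big(X_{v,p,v'}\vee W(r_p,v')\big),$$
according as $v$ belongs to Even or Odd. Here $X_{v,p,v'}$ is the edge variable. These equations form a monotone circuit whose size is polynomial in $n$ and the size of the referee. This completes the proof of Theorem 1. ∎

## 6. Consequences for automata

### Proof of Theorem 2

We use the following consequence of [12] and [6, Sections 2.3 and 4.1]: there are deterministic safety $(\ell,e)$-separators with $(\ell2^e)^{O(1)}$ states. Safety games have polynomial-size monotone circuits, obtained by iterating the predecessor operator. Taking products gives $M(\ell,e)\le(\ell2^e)^{O(1)}$.

Let $n'=\lfloor(n-2)/2\rfloor$, and consider games with $n'$ vertices per player and $n'$ priorities. Add two sinks, with loops of priority 1 and 2. Give every other vertex an edge to the sink that loses for its owner. This removes dead ends and preserves the winner.

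Form the product with the given automaton. It has $(sn)^{O(1)}$ vertices and $e$ priorities, and each of its edge variables is a constant or an edge variable of the original game. Hence
$$M(n',n')\le(sn2^e)^{O(1)}.$$
Theorem 1 gives the result. ∎

**Remark.** Question 1 has a negative answer for unrestricted nondeterministic automata. This was observed in [13] for automata that read vertex names, and it holds without names too.

Guess, within the first $n^2$ letters, $n$ consecutive nonempty factors that each have even maximum. A safety automaton can do this with $O(n^3d)$ states. On a path in an even graph the guess can succeed, because some vertex occurs $n+1$ times. In an odd graph it cannot, because two of the $n+1$ endpoints would coincide and give a closed walk with even maximum.

### Proof of Theorem 3

An alternating automaton accepts a word when Even wins its acceptance game. At position $(q,t)$, the players resolve the transition formula for state $q$ and letter $t$, and reach some $(q',t+1)$. This step has the priority of $q$. An automaton is *weak* if each strongly connected component is entirely accepting or entirely rejecting.

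Take an $(m,d)$-referee with $m=n(d+1)+2$. The new automaton lets the players take turns cutting the play into segments. Its states are tuples $(q,r,p,c)$, where:

- $q$ is an original state;
- $r$ is a reading node;
- $p$ is the largest priority since the last cut, or 0;
- $c$ is the player who must cut next.

On each letter, the players make an original step and $p$ is updated. Player $c$ then chooses whether to cut. A cut supplies $p$ to the referee, and the players play in the referee until the next reading node or leaf. A leaf decides the game. At a reading node, $p$ is reset and the other player must cut next.

These finitely many choices form a positive Boolean transition formula. One extra initial state handles the referee's moves before its first reading node.

Make a state rejecting if Even must cut next, and accepting if Odd must. The referee is acyclic, so $(r,c)$ is constant on each strongly connected component. The automaton is therefore weak. It has $n^{O(\log d/\log\log d)}$ states.

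Suppose Even wins the original acceptance game, and fix a positional winning strategy. For $t<t'$, let $E(t,t')$ contain $(q,p,q')$ if some play following the strategy visits $(q,t)$ and $(q',t')$, with largest priority $p$ between them.

By Ramsey's theorem, there are times $0<t_1<t_2<\cdots$ such that $E(t_i,t_j)$ is the same graph $E$ for all $i<j$. This graph is even. Otherwise we could repeat an odd cycle and splice the corresponding segments into a losing play that follows the positional strategy.

In the new game, Even follows this strategy and, on her turn, cuts at the next time $t_i$. So the play cannot remain in rejecting states forever.

The priorities supplied to the referee follow a path, known to Even as it grows, in the following graph:

- For each state $q$ and priority $p_1$, there is an edge $q\to(q,p_1)$ of priority $p_1$. It represents a segment ended by Odd.
- There is an edge $(q,p_1)\to q'$ of priority $p_2$ whenever $(q,\max(p_1,p_2),q')\in E$. It represents the next segment, ended by Even.
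- Two further vertices, lying on no cycle, account for the segments up to Even's first cut.

This graph has $m$ vertices, and it is even because $E$ is. So Even can avoid Odd's leaves, and she wins the new game. The same argument applies when Odd wins the original game. The two automata are therefore equivalent. ∎

## 7. What remains open

For deterministic separators that are not strong, a factor of $\log\log n$ in the exponent remains between Theorem 2 and the known constructions. Theorem 1 also gives no lower bound for the translation in Theorem 3, because an automaton's transitions need not depend monotonically on the input letter.
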